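# On the wave turbulence theory for the lattice Zakharov–Kuznetsov equation: a counterexample and a short derivation with phase noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Staffilani and Tran stated a derivation of the 3-wave kinetic equation from a stochastic Zakharov–Kuznetsov (ZK) equation on a lattice, for all $d\ge2$. We show that their theorem is false for $d=2$, so it has no proof at full strength. We then give a short proof of a corrected version, in which the modes carry independent phase noises and the nonlinearity has no aliasing in the first variable. For fixed noise and every $d\ge 2$, the two-point function converges to the solution of a broadened kinetic equation for all kinetic times. For $d\ge4$ and slowly vanishing noise, both conclusions of their theorem hold.

## 1. Introduction

Wave turbulence theory predicts that, in a large system with a nonlinearity of size $\lambda$, the mean square amplitudes of the Fourier modes follow a kinetic equation at times $t\sim\lambda^{-2}$. Rigorous results on this scale mostly rest on Feynman diagrams. Lukkarinen and Spohn [LS] treated the lattice nonlinear Schrödinger equation at equilibrium, and Deng and Hani [DH] the continuum equation out of equilibrium. For damped and forced equations see [DK, GH]. Closest to our positive results is the work of Faou [Fa]. He put independent Brownian noises on the phases of a three-wave system, derived the linearized kinetic equation near equilibrium, and left the nonlinear case open.

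Staffilani and Tran [ST] studied the ZK equation
$$\partial_t\psi=-\Delta\partial_{x_1}\psi+\lambda\partial_{x_1}(\psi^2)$$
on a lattice of size $D$, with Gaussian data and a degenerate phase noise; see also [HRST]. Their main theorem [ST, Theorem 3] compares the two-point function, after the limit $D\to\infty$, with an explicit sum of ladder diagrams.

**Theorem (rough statement of Theorems A, B and C).**

- **A.** *The theorem of [ST] fails for $d=2$.*
- **B.** *With the noise of [Fa] and without aliasing, the broadened kinetic equation holds for all $d\ge2$ and all kinetic times, with no relation between $\lambda$ and $D$.*
- **C.** *If moreover $d\ge4$ and the noise vanishes slowly enough with $\lambda$, both conclusions of [ST, Theorem 3] hold.*

We therefore do not prove the theorem of [ST] as stated. We do not settle it for the original noise when $d\ge3$, and Theorem C leaves $d=3$ open. Our noise also acts on the leading diagrams, which [ST] wished to avoid, and the brevity of the proof is partly due to this. Nothing from [ST] is used in the proofs of Theorems A, B and C.

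### 1.1. Novelties of the approach

**(i) Large fields.** When $D\to\infty$ first, the field is large somewhere, and only an $L^2$ norm is conserved. We subtract the stochastic convolution, as in [DD], and apply a weak–strong energy estimate, as in [Da]. The solution is then within $O(\lambda^3)$ of a field with bounded moments of every order.

**(ii) Two correctors replace the diagrams.** We apply the perturbed test function method [PSV] to that field; compare [LO] for weakly coupled oscillators with noise. No classification of graphs and no crossing estimate is needed. The resulting hierarchy is closed by the usual iteration [La].

**(iii) A degenerate resonance.** Shi and Eyink [SE] showed that critical points on resonant manifolds can make collision integrals diverge. For $d=2$ we find a degenerate such point for the lattice ZK dispersion relation. We show that it makes the ladder sum diverge on a set of wave vectors of positive measure.

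## 2. Settings and main results

### 2.1. The set up

Let $N=(2D+1)^d$ and $\mathbb T=[-\frac12,\frac12)$. Let $\Lambda^*$ be the set of $k\in(2D+1)^{-1}\mathbb Z^d\cap\mathbb T^d$ with $k^1\ne0$. Put $\varsigma(k)=\operatorname{sign}k^1$ and
$$\bar\omega(k)=\sin2\pi k^1,\qquad \omega(k)=\bar\omega(k)\sum_{j=1}^d\sin^22\pi k^j,\qquad \mathcal M(k,k_1,k_2)=2\varsigma(k)|\bar\omega(k)\bar\omega(k_1)\bar\omega(k_2)|^{1/2}.$$
A relation $k=k_1+k_2$ in $\mathbb T^d$ is *aliased* if $k^1\neq k_1^1+k_2^1$ as real numbers. For $\nu>0$ we consider
$$da_k=i\omega(k)a_k\,dt+\frac{i\lambda}{N}\sum_{k_1+k_2=k}\mathcal M(k,k_1,k_2)a_{k_1}a_{k_2}\,dt+i\sqrt{2\nu/3}\;a_k\circ dW_k,\qquad a_{-k}=\overline{a_k},\tag{2.1}$$
with aliased terms omitted. The $W_k$ with $k^1>0$ are independent Brownian motions, and $W_{-k}=-W_k$.

The $a_k(0)$ with $k^1>0$ are independent standard complex Gaussians multiplied by $(Nf_{\rm in}(k))^{1/2}$. Here $f_{\rm in}$ is even, continuous almost everywhere, and $0\le f_{\rm in}\le C_0/|k^1|$.

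Equation (2.1) differs from that of [ST] in two ways.

*Aliasing.* It is kept in [ST], but the conservation of $\sum|k^1||a_k|^2$, on which [ST, Proposition 2] rests, requires its omission. With aliasing the scheme is nonlinearly unstable [Fo].

*Noise.* The covariance in [ST] is built on a complement of the span of the vectors $\mathbf 1_{k_1}+\mathbf 1_{k_2}-\mathbf 1_{k_1+k_2}$, with all three momenta in $\{k^1>0\}$. The argument of [ST, §6.1] takes this complement to be orthogonal. The covariance then annihilates $\mathbf 1_{k_1}+\mathbf 1_{k_2}-\mathbf 1_{k_3}-\mathbf 1_{k_4}$ whenever $k_1+k_2=k_3+k_4$ lies in that half space. Yet the same argument needs the corresponding moments to be damped. We use a covariance of full rank.

### 2.2. Two-point function, kinetic equation and leading diagrams

The two-point function is $f(k,\tau)=N^{-1}\mathbb E|a_k(\tau\lambda^{-2})|^2$. We extend it to $\mathbb T^d$ by making $|k^1|f$ constant on the grid cells, and zero on those centred on $k^1=0$.

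Put $\Omega(k,p)=\omega(p)+\omega(k-p)-\omega(k)$ and $\delta_\zeta(\Omega)=\zeta/(\zeta^2+\Omega^2)$. For a kernel $\phi$ define
$$\mathcal C^\phi(g,h)(k)=\int_{\mathbb T^d}|\mathcal M(k,p,k-p)|^2\phi(\Omega)\Big\{g(p)h(k-p)-\varsigma(k)\varsigma(k-p)g(k)h(p)-\varsigma(k)\varsigma(p)g(k)h(k-p)\Big\}dp .$$
The broadened 3-wave kinetic equation is
$$\partial_\tau f=4\,\mathcal C^{\delta_\ell}(f,f),\qquad f(0)=f_{\rm in}.\tag{2.2}$$
We write $f_\ell^\infty$ for its solution, and $f^\circ_\ell$ for the solution when aliased terms are omitted.

Let $\mathcal C_{m+1}(s)$ act on functions of $m+1$ momenta as follows: apply $\mathcal C^{2\cos(s\,\cdot)}$ to the $i$-th and the last variable, and sum over $i\le m$. The ladder terms of [ST] are
$$\mathfrak C_{q,\ell}(\tau)=\int_{\mathbb R_+^q}\frac{(\tau-\lambda^2\sum s_i)_+^q}{q!}\,e^{-\ell\sum s_i}\,\mathcal C_2(s_1)\cdots\mathcal C_{q+1}(s_q)f_{\rm in}^{\otimes(q+1)}\,ds .\tag{2.3}$$
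Their sums are
$$f_{\ell,\rm leading}=\sum_{q\le\mathfrak N/4}\kappa^q\mathfrak C_{q,\ell},\qquad f_{\rm leading}=f_{0,\rm leading},\qquad f_{\rm nonleading}=f-f_{\rm leading}.$$
Here $\mathfrak N=[\mathfrak N_0|\ln\lambda|/\ln\langle\ln\lambda\rangle]^{c_{\mathfrak N}}$, with $\mathfrak N_0>0$ arbitrary and $0<c_{\mathfrak N}\le\frac12$.

The theorem of [ST] asserts that there is $T_*>0$ such that, for $0<\tau<T_*$ and $\ell>0$, as $D\to\infty$ and then $\lambda\to0$:

> (i) $f_{\rm nonleading}(\tau)\to0$ in measure;
>
> (ii) $f_{\rm nonleading}(\tau)+f_{\ell,\rm leading}(\tau)\to f_\ell^\infty(\tau)$ in measure.

In [ST] one finds $\kappa=-1$, the constant $1/\pi$ instead of $4$ in (2.2), and the two sign factors interchanged in the ladders. We treat these as misprints; the consistent value is $\kappa=2$. Theorem A holds with any of these conventions, and with or without aliasing.

### 2.3. Main results

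Let $\mathscr W$ be the normalized Lebesgue measure. A family $P_\lambda$ is *bounded in measure* if $\limsup_{\lambda\to0}\mathscr W(|P_\lambda|>j)\to0$ as $j\to\infty$.

**Theorem A.** *Let $d=2$ and $\kappa\ne0$. Let $0\le Q_0(\lambda)\le Q(\lambda)$ be integers with $Q\to\infty$ and $Q=O(|\ln\lambda|^{1/2})$. There is a continuous $f_{\rm in}>0$, even in each variable, such that for every rational $\tau>0$ the sum $\sum_{q=Q_0}^{Q}\kappa^q\mathfrak C_{q,0}(\tau)$ is not bounded in measure.*

This refutes (i) in two independent ways.

- With $Q_0=0$, it shows that $f_{\rm leading}$ is not bounded in measure. But $\int|k^1|f\,dk$ is bounded, for (2.1) by conservation, and for the model of [ST] according to [ST, Proposition 2].
- The function $f$ does not depend on $\mathfrak N_0$. So (i) for two values of $\mathfrak N_0$ would make the block of terms between the two cut-offs tend to zero. Theorem A excludes this, *whatever the dynamics and the noise*.

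The same arguments refute (ii). Indeed, for fixed $\ell$ and bounded data, $|\mathfrak C_{q,\ell}|\le C(C\tau/\ell)^q$, so $f_{\ell,\rm leading}$ and $f_\ell^\infty$ are bounded for small $\tau$.

**Theorem B.** *Let $d\ge2$ and $\nu>0$. Then $f_\nu^\circ$ is global and, for every $T>0$,*
$$\sup_{0\le\tau\le T}\int_{\mathbb T^d}|k^1|\,|f(k,\tau)-f^\circ_\nu(k,\tau)|\,dk\longrightarrow0$$
*as $\lambda\to0$ and $D\to\infty$, jointly and at any relative rate.*

**Theorem C.** *Let $d\ge4$ and $\kappa=2$. There are $T_*=T_*(d,C_0)>0$ and a noise intensity $\nu(\lambda)\to0$ such that, for $0<\tau<T_*$ and all $\ell,\theta>0$,*
$$\lim_{\lambda\to0}\limsup_{D\to\infty}\mathscr W\big(|f_{\rm nonleading}|>\theta\big)=0,\qquad \lim_{\lambda\to0}\limsup_{D\to\infty}\mathscr W\big(|f_{\rm nonleading}+f_{\ell,\rm leading}-f_\ell^\infty|>\theta\big)=0 .$$

Theorem B needs only Section 3. Section 4 is used for Theorem C and Section 5 for Theorem A.

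## 3. Duhamel expansion and correctors

In this section $\gamma=\nu/3$ and $T$ are fixed, $\lambda$ is small, and constants are independent of $\lambda$ and $D$.

### 3.1. The equation in physical space

Let $X=(\mathbb R/(2D+1)\mathbb Z)\times(\mathbb Z/(2D+1)\mathbb Z)^{d-1}$, with its Haar probability measure. Write $\|\cdot\|_r$ for the norm of $L^r(X)$, and $[\![v]\!]_r=(\mathbb E\|v\|_r^r)^{1/r}$. With $e_k(x)=e^{2\pi ik\cdot x}$, set
$$u_k=N^{-1}|k^1|^{1/2}a_k,\qquad u=\sum_{k\in\Lambda^*}u_ke_k,\qquad I_k=|u_k|^2 .$$
Then $N\,\mathbb EI_k=|k^1|f$.

Let $\mathsf A$ and $m$ be the Fourier multipliers $i\omega(k)-\gamma$ and $(\bar\omega(k)/k^1)^{1/2}\mathbf 1_{|k^1|<1/2}$. Put $B(v,w)=\pi^{-1}\partial_1m(mv\cdot mw)$. The Itô form of (2.1) is
$$du=(\mathsf Au+\lambda B(u,u))\,dt+dM,\qquad dM=\sqrt{2\gamma}\sum_{k^1>0}\xi_k(u)\,dW_k,\qquad \xi_k(u)=iu_ke_k-iu_{-k}e_{-k}.$$

For $1\le r\le\infty$ and $1/r=1/r_1+1/r_2$ we have
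$$\|\mathsf Av\|_r\le C\|v\|_r,\qquad\|e^{t\mathsf A}v\|_r\le Ce^{-\gamma t/2}\|v\|_r,\qquad\|B(v,w)\|_r\le C\|v\|_{r_1}\|w\|_{r_2}.\tag{3.1}$$
Indeed, $\omega$ is a trigonometric polynomial, and the Fourier coefficients of $e^{it\omega}$ have $\ell^1$ norm $O(\langle t\rangle^d)$. The symbols $m$ and $k^1m$ are continuous, compactly supported functions of $k^1$ with derivative in $L^{3/2}$. By the Hausdorff–Young and Hölder inequalities their kernels are integrable.

Integration by parts gives
$$\langle w,B(w,w)\rangle=\pi^{-1}\int_X mw\,\partial_1(mw)^2=0\qquad\text{for real }w\in L^2(X).\tag{3.2}$$
Hence $\|u\|_2^2=\sum I_k$ is conserved and solutions are global.

Rescaling $a$ and $\lambda$, we may assume $C_0=\frac12$. Then $\mathbb P(\|u(0)\|_2>1)\to0$ as $D\to\infty$, and all moments of $\|u(0)\|_2$ are bounded. We replace $u$ by $0$ on that event. This changes each $\mathbb E I^{\otimes j}$ by $o(1)$ in $\ell^1$, uniformly in time. From now on $\|u\|_2\le1$.

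### 3.2. An approximate solution with bounded moments

Let $\mathcal V$ be the space of real fields with spectrum in $\Lambda^*$.

**Lemma 1.** *There is an adapted $\mathcal V$-valued process $V$ with*
$$dV=(\mathsf AV+\lambda B(V,V)+\rho)\,dt+dM$$
*such that, for all $t\ge0$ and $r<\infty$,*
$$[\![V]\!]_r\le C_r,\qquad[\![\rho]\!]_r\le C_r\lambda^3,\qquad[\![u-V]\!]_2\le C\lambda^3 .$$

*Proof.* Let $z(t)=e^{t\mathsf A}u(0)+\int_0^te^{(t-s)\mathsf A}dM$. At each $x$, the first term is dominated by a Gaussian of variance at most $1$. The second has quadratic variation at most $4\gamma\int_0^te^{-2\gamma(t-s)}\|u\|_2^2\,ds\le2$. So $[\![z]\!]_r\le C_r$ by the Burkholder–Davis–Gundy inequality. Define
$$y_1=\int_0^te^{(t-s)\mathsf A}B(z,z)\,ds,\qquad y_2=2\int_0^te^{(t-s)\mathsf A}B(z,y_1)\,ds,\qquad V=z+\lambda y_1+\lambda^2y_2 .$$
The bounds on $V$ and $\rho$ follow from (3.1).

Let $K=\lambda^{-1/2}$. Choose a smooth $\chi$ with $\chi(y)=y$ for $|y|\le K$, $|\chi|\le2K$, and $|\chi'|,|\chi''|\le C$. Put $v=\chi(V)$. By Markov's inequality, $[\![\mathbf 1_{|V|>K}]\!]_r$ is smaller than any power of $\lambda$. The functions $v-V$, $1-\chi'(V)$ and $\chi''(V)$ vanish where $|V|\le K$, and $d\langle M(x)\rangle\le C\,dt$. Itô's formula at each $x$, with Hölder's inequality and (3.1), therefore gives
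$$dv=(\mathsf Av+\lambda B(v,v)+\rho')\,dt+\chi'(V)\,dM,\qquad[\![\rho']\!]_2+[\![v-V]\!]_2+[\![1-\chi'(V)]\!]_2\le C\lambda^3 .$$

Let $w=u-v$. By (3.2) and (3.1),
$$|\langle w,B(u,u)-B(v,v)\rangle|=2|\langle w,B(v,w)\rangle|\le CK\|w\|_2^2 .$$
The noise in the equation for $w$ is $(1-\chi'(V))\,dM$. Hence
$$\frac d{dt}[\![w]\!]_2^2\le(-2\gamma+C\lambda K)[\![w]\!]_2^2+C\lambda^3[\![w]\!]_2+C\lambda^6\le-\gamma[\![w]\!]_2^2+C\lambda^6 .$$
Since $V(0)=u(0)$, we have $[\![w(0)]\!]_2\le C\lambda^3$, and the lemma follows. ∎

### 3.3. Correctors

Call a polynomial $F$ on $\mathcal V$ *tame* if, for some $r\ge2$ and $C$ independent of $D$, it has degree at most $r$ and $|F(v)|\le C(1+\|v\|_r)^r$. Restricting $F$ to affine planes shows that
$$|D^jF(v)[h_1,\dots,h_j]|\le C(1+\|v\|_r)^r\prod_i\|h_i\|_r,\qquad j=1,2.\tag{3.3}$$

The generator of $u$ is $L_0+\lambda L_1$, where
$$L_0F=DF[\mathsf Av]+\gamma\sum_{k^1>0}D^2F[\xi_k(v),\xi_k(v)],\qquad L_1F=DF[B(v,v)] .$$
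Let $\Pi$ denote the average over independent uniform phases of the $v_k$, $k^1>0$. Monomials are eigenfunctions of $L_0$, and $\Pi$ keeps exactly those with eigenvalue $0$. Let $\mathcal R$ annihilate these, and divide each other monomial by minus its eigenvalue. Then $L_0\mathcal RF=\Pi F-F$.

**Lemma 2.** *If $F$ is tame, so are $L_1F$, $\Pi F$ and $\mathcal RF$. Moreover,*
$$\frac d{dt}\mathbb EF(V)=\mathbb E(L_0+\lambda L_1)F(V)+O(\lambda^3),\qquad\mathbb E\,\Pi F(V)=\mathbb E\,\Pi F(u)+O(\lambda^3).\tag{3.4}$$

*Proof.* For $L_1F$ use (3.1) and (3.3).

Let $S_sv$ have coefficients $e^{i\omega(k)s+i\sqrt{2\gamma}W_k(s)}v_k$, and let $\tilde Sv$ have uniform phases instead. Both are sums of independent terms, with means $e^{s\mathsf A}v$ and $0$. Khintchine's inequality at each $x$ gives
$$[\![S_sv]\!]_r\le C_r\|v\|_r,\qquad[\![\tilde Sv]\!]_r\le C_r\|v\|_2 .$$
Thus $|\Pi F(v)|\le C(1+\|v\|_2)^r$. So $\Pi F$ is tame and satisfies (3.3) with $L^2$ norms. With Lemma 1 this gives the second formula in (3.4).

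Each phase of $S_s$ is within $Ce^{-\gamma s}$ of the uniform law in total variation. We may therefore couple $S_s$ and $\tilde S$, mode by mode, so that $[\![S_sv-\tilde Sv]\!]_2^2\le Ce^{-\gamma s}\|v\|_2^2$. Interpolation gives $[\![S_sv-\tilde Sv]\!]_r\le Ce^{-cs}\|v\|_{2r}$. By (3.3),
$$|\mathbb EF(S_sv)-\Pi F(v)|\le Ce^{-cs}(1+\|v\|_{2r})^{r+1}.$$
Since $\mathcal RF(v)=\int_0^\infty(\mathbb EF(S_sv)-\Pi F(v))\,ds$, the polynomial $\mathcal RF$ is tame.

Finally, by Itô's formula the error in the first formula of (3.4) is the expectation of
$$DF(V)[\rho]+\gamma\sum_{k^1>0}D^2F(V)[\xi_k(u-V),\xi_k(u+V)] .$$
As $\|\xi_k(h)\|_r\le2|h_k|$, the sum is at most $C(1+\|V\|_r)^r\|u-V\|_2\|u+V\|_2$. Apply Lemma 1. ∎

A *triad* is a triple $\mathbf k=(k_0,k_1,k_2)$ in $\Lambda^*$ with sum zero and no aliasing. Put
$$\Gamma_{\mathbf k}=\prod_im(k_i),\qquad\Omega_{\mathbf k}=\sum_i\omega(k_i),\qquad U_{\mathbf k}=\prod_iu_{k_i},\qquad\mathcal A=\sum_kI_k^2,$$
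and
$$\mathcal Q(I)_{k_0}=16k_0^1\sum_{k_1,k_2}\Gamma_{\mathbf k}^2\,\delta_\nu(\Omega_{\mathbf k})\big(k_0^1I_{k_1}I_{k_2}+k_1^1I_{k_0}I_{k_2}+k_2^1I_{k_0}I_{k_1}\big).\tag{3.5}$$
Since $4\Gamma_{\mathbf k}^2|k_0^1k_1^1k_2^1|=|\mathcal M|^2$, the equation $\dot I=\mathcal Q(I)$ is the discretization of (2.2), without aliasing, in the variable $I=|k^1|f/N$. By Cauchy–Schwarz and $\sum I_k\le1$,
$$\sum_{\mathbf k}I_{k_0}I_{k_1}I_{k_2}\le\mathcal A .\tag{3.6}$$

**Proposition 3.** *Let $F=\langle g,I^{\otimes j}\rangle$ with $g:(\Lambda^*)^j\to[-1,1]$. In the kinetic time variable, for $0\le\tau'\le\tau\le T$,*
$$\Big|\,\mathbb EF(I(\tau))-\mathbb EF(I(\tau'))-\int_{\tau'}^\tau\mathbb E\sum_k\partial_kF\,\mathcal Q(I)_k\Big|\le C_j\Big(\lambda+\int_{\tau'}^\tau\mathbb E\mathcal A\Big),$$
*where $\partial_k=\partial/\partial I_k$.*

*Proof.* The polynomial $F$ is tame, $L_0F=0$, and $\Pi L_1F=0$ because $L_1F$ has odd degree. Put $F_1=\mathcal RL_1F$ and $F_2=\mathcal RL_1F_1$. Then
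$$(L_0+\lambda L_1)(F+\lambda F_1+\lambda^2F_2)=\lambda^2\Pi L_1F_1+\lambda^3L_1F_2 .$$
Integrating (3.4) over a time at most $T\lambda^{-2}$ gives
$$\mathbb EF(I(\tau))-\mathbb EF(I(\tau'))=\int_{\tau'}^\tau\mathbb E\,\Pi L_1F_1(u)+O(\lambda).$$
It remains to compute $\Pi L_1F_1$. From the definition of $B$,
$$L_1F=\sum_{\mathbf k}c_{\mathbf k}U_{\mathbf k},\qquad c_{\mathbf k}=-2ik_0^1\Gamma_{\mathbf k}(\partial_{k_0}+\partial_{-k_0})F .\tag{3.7}$$

A triad contains no opposite pair, since $0\notin\Lambda^*$. So $U_{\mathbf k}$ has eigenvalue $i\Omega_{\mathbf k}-\nu_{\mathbf k}$, where $\nu_{\mathbf k}=3\gamma=\nu$ if the entries are distinct, and $\nu_{\mathbf k}=5\gamma$ if two coincide. Hence
$$\Pi L_1F_1=\sum_{\mathbf k}\frac{c_{\mathbf k}\,\Pi L_1U_{\mathbf k}+\Pi(U_{\mathbf k}L_1c_{\mathbf k})}{\nu_{\mathbf k}-i\Omega_{\mathbf k}} .$$

The first two derivatives of $F$ in $I$ are bounded by $j^2$. By (3.7) applied to $c_{\mathbf k}$, the polynomial $L_1c_{\mathbf k}$ is a sum of terms $U_{\mathbf k'}$ with bounded coefficients depending only on $I$. Now $\Pi(U_{\mathbf k}U_{\mathbf k'})$ vanishes unless $\mathbf k'$ is a permutation of $-\mathbf k$. By (3.6), these terms contribute $O(\mathcal A)$.

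Triads of the form $(k,k,-2k)$, up to order, contribute $O(\sum_k(I_k^2+I_kI_{2k}))$, both here and through (3.5). This is $O(\mathcal A)$, because doubling is injective on a grid of odd size.

For the other triads, $\Pi(u_pu_{p'}u_{k_1}u_{k_2})$ vanishes unless $\{p,p'\}=\{-k_1,-k_2\}$. Therefore
$$\Pi L_1U_{\mathbf k}=4i\Gamma_{\mathbf k}\big(k_0^1I_{k_1}I_{k_2}+k_1^1I_{k_0}I_{k_2}+k_2^1I_{k_0}I_{k_1}\big).$$
Pairing $\mathbf k$ with $-\mathbf k$ replaces $(\nu-i\Omega_{\mathbf k})^{-1}$ by $\delta_\nu(\Omega_{\mathbf k})$. We obtain $\Pi L_1F_1=\sum_k\partial_kF\,\mathcal Q(I)_k+O(\mathcal A)$. ∎

## 4. Dispersive estimates for $d\ge4$

In Sections 4 and 5 we write $k$ for $2\pi k$, so that $\bar\omega(k)=\sin k^1$. Measures on the torus remain normalized.

**Proposition 4.** *Let $d\ge4$ and $\kappa=2$. There is $T_*(d,C_0)>0$ such that, for $\tau<T_*$, the following limits hold in $L^1(|\bar\omega|\,dk)$, for some function $f_0^\infty(\tau)$.*

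*(a) $f_{\ell,\rm leading}\to f_\ell^\infty$ as $\lambda\to0$, for each $\ell\ge0$.*

*(b) $f_\ell^\infty\to f_0^\infty$ and $f_\ell^\circ\to f_0^\infty$ as $\ell\to0$.*

*Proof.* We use the variable $n=|\bar\omega|f$, so that $0\le n_{\rm in}\le A:=2\pi C_0$. For $\operatorname{Re}\zeta>0$, the operator $4\mathcal C^{\delta_\zeta}$ becomes
$$\mathcal K_\zeta(g,h)(k)=16\,\bar\omega(k)\int\delta_\zeta(\Omega)\big\{\bar\omega(k)g(p)h(k-p)-\bar\omega(k-p)g(k)h(p)-\bar\omega(p)g(k)h(k-p)\big\}dp .$$
Let $c_q(\zeta)$ be the Taylor coefficients of the solution of $\dot n=\mathcal K_\zeta(n,n)$:
$$c_0=n_{\rm in},\qquad(q+1)c_{q+1}=\sum_{i+j=q}\mathcal K_\zeta(c_i,c_j).$$
Steps 1–3 apply with or without the aliased terms.

**Step 1: Two integral bounds.** Put
$$\beta=|\bar\omega(p)|+|\bar\omega(k-p)|,\qquad\varrho(k)=\prod_{j=2}^4|\sin2k^j|,\qquad L=1-\ln\varrho,\qquad w=e^{L/8}.$$
Note that $\beta\ge|\bar\omega(k)|$. We claim that, for $\phi\in L^1(\mathbb R)$,
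$$\int|\phi(\Omega)|\,|\bar\omega(k)|\beta\,w(p)w(k-p)\,dp\le C\|\phi\|_1L(k),\tag{4.1}$$
$$\int|\phi(\Omega)|\,\beta^2\,w(p)w(k-p)\,dp\le C\|\phi\|_1\varrho(k)^{-1/3}.\tag{4.2}$$

For fixed $k$ and $p^1$, the function $\Omega$ is a constant plus $\sum_{j\ge2}R_j\cos(2p^j+\varphi_j)$, where $2R_j=|\bar\omega(p)+\bar\omega(k-p)e^{2ik^j}|$. Thus
$$2R_j\ge\tfrac12\beta|\sin2k^j|,\qquad 2R_j\ge\big||\bar\omega(p)|-|\bar\omega(k-p)|\big|=\beta^{-1}|\bar\omega(k)\sin(2p^1-k^1)|.\tag{4.3}$$

Consider the image of the measure $|\sin2y\,\sin2(k^j-y)|^{-1/8}dy$ under $y\mapsto\cos(2y+\varphi_j)$. Its density is uniformly bounded in $L^{3/2}$, by a change of variables, Hölder's inequality and $\frac3{16}+\frac3{16}+\frac12<1$. By Young's inequality, a convolution of three $L^{3/2}$ functions is bounded. So the integral of $|\phi(\Omega)|w(p)w(k-p)$ in $p^2,p^3,p^4$ is at most $C\|\phi\|_1/R$, where $R=(R_2R_3R_4)^{1/3}$.

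By (4.3),
$$\beta^2/R\le C\varrho^{-1/3},\qquad|\bar\omega(k)|\beta/R\le C\min\big(\varrho^{-1/3},|\sin(2p^1-k^1)|^{-1}\big).$$
Integration in the remaining variables proves (4.1) and (4.2).

**Step 2: A majorant.** Let $b_q\ge|c_q|$ be defined by the same recursion with absolute values in all kernels. Let $\mathsf b=CA\|\delta_\zeta\|_1$, with $C$ large. By induction on $r$,
$$\sum_{q\le r}b_q\tau^q\le Ae^{\mathsf b\tau L}\qquad\text{for }\mathsf b\tau\le\tfrac18 .$$
Indeed, this bound is at most $Aw$. So by (4.1) the next partial sum is at most $A+\int_0^\tau A\mathsf bLe^{\mathsf bsL}\,ds=Ae^{\mathsf b\tau L}$. Consequently
$$|c_q(\zeta)|\le Aw\,(CA\|\delta_\zeta\|_1)^q.\tag{4.4}$$
From $|\delta_\zeta(\Omega)|=|\zeta|/|(\zeta+i\Omega)(\zeta-i\Omega)|$ we also get
$$\|\delta_\zeta\|_1\le C\ln(2+|\operatorname{Im}\zeta|/\operatorname{Re}\zeta).\tag{4.5}$$

**Step 3: The limit $\zeta\to0$.** Let $\zeta\to0$ with $|\operatorname{Im}\zeta|/\operatorname{Re}\zeta$ bounded. We show by induction that $c_q(\zeta)$ has a limit $c_q(0)$ in $L^1$.

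Both $|\Omega|$ and, up to a factor $2$, $\beta$ are symmetric in the three momenta $-k,p,k-p$. So (4.2) gives
$$\|\mathcal K_\zeta(g,h)\|_1+\|\mathcal K_\zeta(h,g)\|_1\le C\int|g|\varrho^{-1/3}\qquad\text{if }|h|\le w .$$
Since $w\varrho^{-1/3}$ is integrable, we may replace the $c_i(\zeta)$ in the recursion by their limits. We may then approximate these by bounded truncations, and the truncations by Fejér means. It thus suffices to prove that $\mathcal K_\zeta(g,h)$ converges for trigonometric polynomials $g,h$.

Write $\delta_\zeta(\Omega)=\int_0^\infty e^{-\zeta s}\cos(s\Omega)\,ds$. By the decay of Bessel functions, the integral in $p^2,p^3,p^4$ is $O(\prod_{j=2}^4\langle sR_j\rangle^{-1/2})$. Its integral in $s$ is $O(1/R)$, by Hölder's inequality. As $\beta^2/R\le C\varrho^{-1/3}$, dominated convergence gives the limit.

For an aliased term, $\omega(p)$, $\omega(k-p)$ and $-\omega(k)$ have the same sign, so $|\Omega|\ge|\bar\omega(k)|^3$. Such terms vanish in the limit. Hence $c_q(0)$ is the same with or without them.

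Now $\|\delta_\ell\|_1=\pi$. By (4.4), the series $\sum c_q(\ell)\tau^q$ converges for $\tau<T_*$, uniformly in $\ell>0$. It equals $|\bar\omega|f_\ell^\infty$, or $|\bar\omega|f_\ell^\circ$ without aliasing, by uniqueness for ordinary differential equations in $L^1$. This proves (b), with $|\bar\omega|f_0^\infty=\sum c_q(0)\tau^q$.

**Step 4: The ladders.** For $q\ge1$, insert into (2.3) the formula
$$\frac{y_+^q}{q!}=\frac1{2\pi i}\int_{\operatorname{Re}z=q/\tau}e^{zy}z^{-q-1}\,dz .$$
The integrals in the $s_i$ then factor, and each produces the kernel $2\delta_{\ell+\lambda^2z}$. By the Leibniz rule, the resulting product of operators is the $q$-th derivative at $\tau=0$ of the solution of the quadratic equation. Therefore
$$2^q|\bar\omega|\,\mathfrak C_{q,\ell}=\frac{q!}{2\pi i}\int_{\operatorname{Re}z=q/\tau}e^{z\tau}z^{-q-1}c_q(\ell+\lambda^2z)\,dz .$$

Put $z=(q/\tau)(1+iy)$. By (4.4) and (4.5), the integrand is at most
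$$Aw\,(CA\tau)^q\,\langle y\rangle^{-q/2-1}\,dy,$$
uniformly in $\ell\ge0$ and $\lambda$. As $\lambda\to0$ we have $c_q(\ell+\lambda^2z)\to c_q(\ell)$ in $L^1$. This is clear for $\ell>0$, and is Step 3 for $\ell=0$. Hence $2^q|\bar\omega|\mathfrak C_{q,\ell}\to\tau^qc_q(\ell)$. After decreasing $T_*$ we may sum in $q$, and (a) follows. ∎

## 5. Ladder graph estimates for $d=2$

A *reflection* is one of the four maps $(k^1,k^2)\mapsto(\pm k^1,\pm k^2)$. We put $\Theta(p,p')=\omega(p)+\omega(p')-\omega(p+p')$.

### 5.1. A degenerate resonance

**Lemma 5.** *There is $p_*=(a,b)$, with $\pi/4<a<\pi/3$ and $0<b<\pi/6$, such that:*

*(a) $\omega(2p_*)=2\omega(p_*)$ and $\det\nabla^2\omega(p_*)=0$;*

*(b) $\partial_1\omega(p_*)\ne\partial_1\omega(p_*+p')$ whenever $p'\neq-2p_*$ is a reflection of $p_*$ or of $2p_*$.*

*Proof.* Let $c=\cos a$, $S=1-c^2$ and $y=\sin^2b$. Direct computation gives $2\omega(p_*)-\omega(2p_*)=2G\sin a$ and $\det\nabla^2\omega(p_*)=2H$, where
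$$G=4cy^2-(4c-1)y+S(1-4c^3),\qquad H=S(6-9S-y)(1-2y)-2c^2y(1-y).$$

Let $3^{-1/2}\le c\le4^{-1/3}$. Then $G\ge0$ at $y=0$, with equality only at the right endpoint. At $y=\frac14$ we have $G=\frac14-\frac34c+S(1-4c^3)$. This decreases in $c$ and equals $-0.029\ldots$ at $c=3^{-1/2}$. So $G$ has a unique root $y(c)\in[0,\frac14)$, which is continuous in $c$.

At $c=3^{-1/2}$ we have $S=\frac23$ and $y>0$, so $H<0$. At $c=4^{-1/3}$ we have $S<\frac23$ and $y=0$, so $H>0$. An intermediate value of $c$ gives (a).

For (b), use $\partial_1\omega(k)=\cos k^1\,(3\sin^2k^1+\sin^2k^2)$. At $p_*$ it exceeds $3cS>1$. If the first coordinate of $p_*+p'$ is $0$, $2a$ or $3a$, then $\partial_1\omega(p_*+p')\le1$. The only other case is $p_*+p'=(-a,3b)$, and there $\sin^23b=y(3-4y)^2>y$. ∎

For reflections $\sigma,\sigma'$, consider the trigonometric polynomials
$$\Theta(2\sigma p_*,k-2\sigma p_*),\qquad\Theta(\sigma'p_*,-k),\qquad\Theta(\sigma'p_*,2\sigma p_*-k).\tag{5.1}$$
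Each has nonzero mean in $k$. We fix a closed ball $U\subset\{0<k^1<\pi,\ k^1\ne2a\}$ on which none of them vanishes.

### 5.2. A lower bound for the last ladder term

Let $\mathcal X$ be the Banach space of continuous real functions on the torus that are even in each variable. Fix $\tau>0$, and put $t=\tau\lambda^{-2}$ and $q=Q(\lambda)$. Write $\mathfrak C_q[g]$ for $\mathfrak C_{q,0}(\tau)$ with datum $g$.

**Proposition 6.** *Let $M>0$. For all small $\lambda$ there are $g_1,g_2,g_3\in\mathcal X$, bounded by $1$, with the following property. The coefficient of $A_1A_2A_3^{q-1}$ in $\mathfrak C_q[A_1g_1+A_2g_2+A_3g_3]$ exceeds $M^q$ in absolute value on a set of measure at least $\mathscr W(U)/2$.*

*Proof.* **Step 1: Trees.** Expanding (2.3) gives $3^qq!$ binary trees with $q$ vertices and $q+1$ leaves.

- At a *gain* vertex, the momentum is the sum of the momenta $p,p'$ of the two children. The resonance function is $\Theta(p,p')$.
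- At a *loss* vertex, the momentum $p'$ passes unchanged to one child. The other child, the *partner*, has a free momentum $p$. The resonance function is $\Theta(p,-p')$.

Call a leaf *direct* if its path to the root contains no partner. The momenta of the leaves are integrated uniformly, under the single constraint that the direct ones add up to the root momentum $k$.

The integrand is the product of the data at the leaves, of vertex factors bounded by $4$, and of $\lambda^{2q}W$, where
$$W=\int_{\mathbb R_+^q}\frac{(t-\sum s_i)_+^q}{q!}\prod_{i=1}^q2\cos(s_i\Omega_i)\,ds .$$
This weight is symmetric in the resonance functions $\Omega_i$ of the vertices.

**Step 2: The weight.** For $n\ge2$, two integrations by parts give
$$\int_0^{t'}\frac{(t'-s)^n}{n!}\cos(s\Omega)\,ds=\int_0^{t'}\frac{(t'-s)^{n-2}}{(n-2)!}\,\frac{1-\cos s\Omega}{\Omega^2}\,ds .$$
Suppose that $c\le|\Omega_1|\le C$. Using this identity in $s_1$ and in $s_i$, we get
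$$|W|\le C^q\,t^{2q-2}\langle t\Omega_i\rangle^{-2}\qquad\text{for each }i\ge2.\tag{5.2}$$

If also $|\Omega_i|\le1/t$ for all $i\ge2$, use the identity in $s_1$ only. The integrand is then nonnegative, and $2\cos(s_i\Omega_i)\ge1$. Restricting to $s_1\le t/2$ and $s_i\le t/(4q)$ gives
$$W\ge c^qq^{-2q}t^{2q-2}.\tag{5.3}$$

**Step 3: The data.** Let $e$ be a unit null vector of $\nabla^2\omega(p_*)$. The function $h\mapsto\Omega(2p_*,p_*+h)$ is even. By Lemma 5(a), it is $O(x^4+y^2)$ at $h=xe+ye^\perp$. So, for a small fixed $\eta$, we have $|\Omega(\xi,p)|\le1/t$ whenever
$$|\xi-2p_*|\le\eta/t,\qquad p\in\mathcal B:=\{p_*+xe+ye^\perp:\ |x|\le\eta t^{-1/4},\ |y|\le\eta t^{-1/2}\}.$$

Choose $\chi,g_3\in\mathcal X$ with values in $[0,1]$, supported in the reflections of this disc and of $\mathcal B$ respectively, with
$$\int\chi\asymp t^{-2},\qquad\int g_3\asymp t^{-3/4}.$$
For an integer $Y$, put $g_1(k)=\cos Yk^1$ and $g_2=\chi g_1$.

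The coefficient we want is a sum over trees with one leaf $g_1$, one leaf $g_2$ and $q-1$ leaves $g_3$. Let $\xi'$ and $\xi$ be the momenta of the first two. The integrand contains
$$\tfrac12\cos Y(\xi'+\xi)^1+\tfrac12\cos Y(\xi'-\xi)^1 .$$
Let $Y\to\infty$ with $\lambda$ and $k$ fixed. By the Riemann–Lebesgue lemma, a term survives only if its phase is constant under the constraint. This happens only for the first cosine, and only when these two leaves are exactly the direct ones.

The coefficient therefore equals $\frac12\cos(Yk^1)Z(k)+o(1)$. Here $Z$ is the sum over those trees, with $g_1,g_2$ replaced by $1,\chi$. For large $Y$, the coefficient is at least $\frac18\inf_U|Z|$ in absolute value on half of $U$. It suffices to prove that $\inf_U|Z|^{1/q}\to\infty$.

**Step 4: The surviving trees.** Let $k\in U$. In each tree of $Z$, one gain vertex joins two lines of momenta $\xi$ and $k-\xi$ into the root line. By (5.1), its resonance function $\Omega_1$ is bounded away from zero. All other vertices on these three lines are loss vertices, whose partners have only leaves $g_3$ below them.

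The momentum $\xi$ and the momenta of the leaves $g_3$ are integrated freely. Split each integral into $4^q$ pieces, according to the reflections near which they lie. Say that $\xi$ is near $2\sigma p_*$. Call a piece *main* if every partner is a leaf, is attached to the line $\xi$, and lies near $\sigma p_*$. Put
$$E=\lambda^{2q}t^{2q-2}\Big(\int\chi\Big)\Big(\int g_3\Big)^{q-1}.$$

In a main piece, the three momenta of each loss vertex have first coordinates of the same sign. So all main pieces have the sign $(-1)^{q-1}$, by (5.3). At least one has $\sigma=\mathrm{id}$. It involves no aliasing, and its vertex factors are bounded below. The main pieces thus add up to at least $c^qq^{-2q}E$ in absolute value.

Any other piece has a vertex $i$, with a leaf $g_3$ of momentum $p$ as a child, of one of three types.

1. The other child is also a leaf $g_3$. This occurs whenever some partner is not a leaf.
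2. The leaf is a partner on the line $\xi$, and $p$ is not near $\sigma p_*$.
3. The leaf is a partner on the line $k$ or $k-\xi$.

In cases 1 and 2, Lemma 5(b) and symmetry give $|\partial\Omega_i/\partial p^1|\ge c$ near the relevant reflection of $p_*$. Integrating first in $p^1$, and then in $p^2$ over a length $O(t^{-1/4})$, we find
$$\int g_3(p)\langle t\Omega_i\rangle^{-2}\,dp\le Ct^{-5/4}\le Ct^{-1/2}\int g_3 .$$
In case 3, $|\Omega_i|\ge c$ by (5.1), and the same final bound holds. By (5.2), each such piece is at most $C^qt^{-1/2}E$.

There are at most $(Cq)^q$ pieces, and $q\ln q=o(\ln t)$. So the main pieces dominate, and
$$|Z(k)|\ge\tfrac12c^qq^{-2q}E\ge(c'\tau)^qq^{-2q}\,t^{(q-13)/4}.$$
The $q$-th root of the right side tends to infinity. ∎

## 6. The proofs of the main theorems

### 6.1. Proof of Theorem A

We use the Remez inequality of Brudnyi and Ganzburg [BG]. If $\mathsf p$ is a polynomial of degree at most $n$, $K\subset\mathbb R^m$ is a convex body, and $E\subset K$ is measurable, then
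$$\sup_K|\mathsf p|\le(4m|K|/|E|)^n\sup_E|\mathsf p| .$$
We also use the classical fact that the coefficients of $\mathsf p$ are at most $C_m^n\sup_{[-1,1]^m}|\mathsf p|$.

Let $P_\lambda[g]=\sum_{q=Q_0}^Q\kappa^q\mathfrak C_q[g]$. For rational $\tau>0$ and $j\in\mathbb N$, the set
$$\mathcal F_{\tau,j}=\{g\in\mathcal X:\ \mathscr W(|P_\lambda[g]|>j)\le\mathscr W(U)/8\text{ for all }\lambda<1/j\}$$
is closed. Suppose that it contains a closed ball with centre $g$ and radius $3r$. Take $g_1,g_2,g_3$ from Proposition 6, and consider
$$\mathsf p_k(A)=P_\lambda\big[g+r(A_1g_1+A_2g_2+A_3g_3)\big](k),\qquad A\in[-1,1]^3 .$$
This polynomial has degree at most $Q+1$.

By Fubini's theorem, for $k$ outside a set of measure $\mathscr W(U)/4$, we have $|\mathsf p_k|\le j$ on at least half of the cube. For those $k$, all coefficients of $\mathsf p_k$ are at most $C^Qj$.

But the monomial $A_1A_2A_3^{Q-1}$ has top degree. Its coefficient is therefore $\kappa^Qr^{Q+1}$ times the one in Proposition 6. For large $M$ this is a contradiction.

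So every $\mathcal F_{\tau,j}$ has empty interior. By Baire's theorem, some strictly positive $f_{\rm in}\in\mathcal X$ lies in none of them. ∎

### 6.2. Proof of Theorem B

In the variable $n=|k^1|f$, equation (2.2) without aliasing is the continuum form of (3.5). Its kernels are bounded and continuous, so its right side is a bounded quadratic map on $L^1$. The gain term is nonnegative, and the other terms are at most $C\|n\|_1|n|$ in absolute value. So positivity is preserved. Symmetrizing and using $k_0^1+k_1^1+k_2^1=0$ shows that $\int n$ is conserved. Hence the solution is global.

Let $J_k(\tau)$ be the integral of $n(\tau)$ over the cell of $k$. Then
$$\dot J=\mathcal Q(J)+o(1)\qquad\text{in }L^1([0,T];\ell^1),\quad\text{as }D\to\infty .$$
For continuous $n$ this is convergence of Riemann sums. It extends to $n\in L^1$ by the uniform bilinear bounds and dominated convergence.

First apply Proposition 3 to $F=\mathcal A$. By (3.5) and (3.6), $|\sum_kI_k\mathcal Q(I)_k|\le C\mathcal A$. Gronwall's inequality gives
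$$\sup_{\tau\le T}\mathbb E\mathcal A\le C(\lambda+N^{-1}).$$

Next put $e_j(\tau)=\|\mathbb EI(\tau)^{\otimes j}-J(\tau)^{\otimes j}\|_{\ell^1}$, so that $e_j\le2$. The initial modes are independent up to the symmetry $k\mapsto-k$, and the tuples with $k_i=\pm k_{i'}$ carry mass $O(1/N)$. So $e_j(0)\to0$.

We have $\mathcal Q(I)=\mathsf Q(I\otimes I)$, where $\mathsf Q$ is linear from $\ell^1((\Lambda^*)^2)$ to $\ell^1(\Lambda^*)$, with norm at most some $C_1$. Taking the supremum over $g$ in Proposition 3 gives, for each $j$ and uniformly in $\tau'\le\tau\le T$,
$$e_j(\tau)\le e_j(\tau')+C_1j\int_{\tau'}^\tau e_{j+1}+o(1).$$

Suppose that $e_j(\tau')\to0$ for all $j$, and let $h=1/(4C_1)$. Iterating $r$ times,
$$\sup_{\tau'\le\tau\le\min(\tau'+h,T)}e_j(\tau)\le o(1)+2\binom{j+r-1}{r}4^{-r}\le o(1)+2^{j-r}.$$
Since $r$ is arbitrary, $e_j\to0$ uniformly on that interval. Finitely many steps cover $[0,T]$.

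The case $j=1$ is the theorem, because the cell averages of $n(\tau)$ converge to $n(\tau)$ in $L^1$, uniformly on $[0,T]$. ∎

### 6.3. Proof of Theorem C

By Theorem B, we can choose $\lambda_j\downarrow0$ such that, for noise intensity $\nu=1/j$ and $\lambda\le\lambda_j$,
$$\limsup_{D\to\infty}\ \sup_{\tau\le T_*}\int|k^1|\,|f-f^\circ_{1/j}|\,dk\le1/j .$$
Put $\nu(\lambda)=1/j$ for $\lambda_{j+1}<\lambda\le\lambda_j$.

By Proposition 4(b), $f\to f_0^\infty$ in measure as $D\to\infty$ and then $\lambda\to0$. By Proposition 4(a), $f_{\rm leading}\to f_0^\infty$, which gives (i). By the same proposition, $f_{\ell,\rm leading}\to f_\ell^\infty$ for each $\ell>0$, which gives (ii). ∎

## References

[BG] Yu. A. Brudnyi and M. I. Ganzburg, On an extremal problem for polynomials in $n$ variables, *Math. USSR Izv.* 7 (1973).

[Da] C. M. Dafermos, The second law of thermodynamics and stability, *Arch. Ration. Mech. Anal.* 70 (1979).

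[DD] G. Da Prato and A. Debussche, Two-dimensional Navier–Stokes equations driven by a space-time white noise, *J. Funct. Anal.* 196 (2002).

[DH] Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, *Invent. Math.* 233 (2023).

[DK] A. Dymov and S. Kuksin, Formal expansions in stochastic model for wave turbulence 1: kinetic limit, *Comm. Math. Phys.* 382 (2021).

[Fa] E. Faou, Linearized wave turbulence convergence results for three-wave systems, *Comm. Math. Phys.* 378 (2020); arXiv:1805.11269.

[Fo] B. Fornberg, On the instability of leap-frog and Crank–Nicolson approximations of a nonlinear partial differential equation, *Math. Comp.* 27 (1973).

[GH] R. Grande and Z. Hani, Rigorous derivation of damped–driven wave turbulence theory, *Arch. Ration. Mech. Anal.* 250 (2026), no. 27.

[HRST] A. Hannani, M. Rosenzweig, G. Staffilani and M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation – generalization for the inhomogeneous kinetic limit, arXiv:2210.17445.

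[La] O. E. Lanford III, Time evolution of large classical systems, *Lecture Notes in Physics* 38 (1975).

[LO] C. Liverani and S. Olla, Toward the Fourier law for a weakly interacting anharmonic crystal, *J. Amer. Math. Soc.* 25 (2012).

[LS] J. Lukkarinen and H. Spohn, Weakly nonlinear Schrödinger equation with random initial data, *Invent. Math.* 183 (2011).

[PSV] G. Papanicolaou, D. Stroock and S. R. S. Varadhan, Martingale approach to some limit theorems, *Duke Univ. Math. Ser.* III (1977).

[SE] Y.-K. Shi and G. Eyink, Resonance Van Hove singularities in wave kinetics, *Physica D* 332 (2016); arXiv:1507.08320.

[ST] G. Staffilani and M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation, arXiv:2106.09819. We refer to the version whose main theorem is stated with resonance broadening.
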